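\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Time slices of the singular set]{Every time slice of the singular set for the Navier-Stokes equations lies on a rectifiable curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
Let $v$ be a suitable weak Leray-Hopf solution of the three-dimensional Navier-Stokes equations, and let $\sigma(T)$ be its singular set at time $T$. We prove that $\sigma(T)$ is always contained in a curve of finite length. No assumption is made on the pressure, and $T$ may be a first blow-up time. More precisely, the covering numbers of $\sigma(T)$ are integrable with respect to the radius, with a bound in terms of the dissipation. The same proof gives, in the absence of a force, the endpoint estimates
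$$\nabla^n v\in L^\infty_tL^{\frac{2}{n+1}}_{x}\quad\textrm{locally in }\R^3\times(0,\infty),\textrm{ for every }n.$$
The main tool is an $\eps$-regularity criterion at one scale, in which the dissipation carries a weight that vanishes at the final time. We also show that, when the force is allowed to vary, a generic pair (solution, force) has at most one singular point at each positive time.

\section{Introduction}
We study the incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tv-\Delta v+v\cdot\nabla v+\nabla\pi=f,\quad\nabla\cdot v=0,\quad v(\cdot,0)=v_0\quad\textrm{in }\R^3\times(0,T).
\end{equation}
The force $f$ is divergence-free and smooth in space. The main case is $f=0$.

Leray \cite{Le} constructed global weak solutions for all finite energy data. He also found the basic restriction on their singular \emph{times}: the bounded intervals $I_j$ complementary to those times satisfy
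\begin{equation}\label{Leraysum}
\sum_j|I_j|^{\frac12}<\infty.
\end{equation}
The study of singular \emph{points} was begun by Scheffer \cite{Sch}. For a suitable weak solution, write
$$\sigma(T):=\{x:(x,T)\textrm{ is a singular point of }v\}.$$
The theorem of Caffarelli, Kohn and Nirenberg \cite{CKN} implies $\mathcal H^1(\sigma(T))=0$. Logarithmic refinements of the Hausdorff gauge were obtained in \cite{CL} and \cite{LR}. These questions have become more concrete in 2026. Blow-up with a smooth force was constructed by OpenAI, and Alp\"oge and Buckmaster have announced blow-up without a force. We refer to \cite{LR2} for a proof of the first result and for references to both.

A Hausdorff measure bound says little about how the singular points are arranged. For instance, a countable compact subset of $\R^3$ can have box-counting dimension three. For the singular set in space-time, the parabolic box-counting dimension was bounded by $\frac53$ in \cite{RS} and by $\frac76$ in \cite{WY}; see also \cite{LCR}. To our knowledge, the value $1$ has not been reached for that set.

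Barker and Wang \cite{BW} asked which assumptions on $\pi$ make $\sigma(T)$ smaller at a first blow-up time. They proved that certain supercritical bounds on $\pi$ lower the Hausdorff dimension, and that endpoint scale-invariant bounds lower it to zero. Our starting point is the unconditional form of their question.
\begin{itemize}
\item[]\textbf{(Q)} \textit{With no hypothesis on the pressure or the velocity, what structure does $\sigma(T)$ have beyond being $\mathcal H^1$-null? Is there a counterpart of \eqref{Leraysum} in space?}
\end{itemize}

\subsection{Main Results}
For $S\subset\R^n$, let $N(S,r)$ be the largest number of points of $S$ with mutual distances at least $r$. The class $\mathcal F$ of forces and the class of solutions are defined in Section \ref{prelim}. That class contains every weak Leray-Hopf solution up to its first blow-up time.

\begin{theorem}\label{curve}
There are universal constants $\eps_0,C>0$ with the following property. Let $v$ be a suitable weak Leray-Hopf solution on $\R^3\times(0,T)$ with force $f\in\mathcal F$. Let $R\in(0,\sqrt T]$ satisfy $R^2\|\nabla f\|_{L^1(0,T;L^\infty)}\le\eps_0$, and put
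$$D:=\int_{T-R^2}^T\int_{\R^3}|\nabla v|^2dxdt.$$
Then
\begin{equation}\label{entropy}
\int_0^RN(\sigma(T),r)\,dr\le CD.
\end{equation}
Moreover, $\sigma(T)$ is covered by at most $CD/R$ Lipschitz curves, of total length at most $CD$. In particular, $\sigma(T)$ is contained in a single curve of finite length.
\end{theorem}

When $f=0$ one can take $R=\sqrt T$, and then $D\le\frac12\|v_0\|_{L^2}^2$.

\begin{remark}
By \eqref{entropy}, $\sigma(T)$ has upper box-counting dimension at most one, and its one-dimensional Minkowski content and packing measure vanish. Integrability of $N$, and not merely the bound $N=o(1/r)$, is what produces the curve. Consider a four-corner Cantor set whose $k$-th generation has $4^k$ squares of side $4^{-k}/k$. It is $\mathcal H^1$-null and has $N=o(1/r)$. However, a curve through it needs length at least $c/k$ in the gaps of generation $k$, for every $k$. Theorem \ref{curve} excludes such a set from being a time slice of the singular set.
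\end{remark}

The proof is quantitative, and so it also gives information on smooth solutions.

\begin{theorem}\label{derivatives}
For each integer $n\ge1$ there is a constant $C_n$ with the following property. If $v$ is a suitable weak Leray-Hopf solution on $\R^3\times(0,T)$ with $f=0$, then
\begin{equation}\label{trace}
\int_{\R^3\setminus\sigma(T)}\Big(|\nabla^nv(x,T)|^{\frac2{n+1}}-\frac{C_n}{T}\Big)_+dx\le C_n\|v_0\|_{L^2(\R^3)}^2.
\end{equation}
\end{theorem}

Thus the kinetic energy controls derivatives of every order, at every time, with the exponent dictated by scaling. The case $n=1$ is close to Constantin's $L^1$ bound on the vorticity \cite{Con}. Space-time bounds for higher derivatives were proved in \cite{Vas}, \cite{CV} and \cite{VY}.

The closest earlier work that we know of is Yang's paper \cite{Yang}, which proves trace estimates for derivatives of the vorticity. At a fixed time these are of weak type. On the level of the singular set, weak type corresponds to $N(\sigma(T),r)=O(1/r)$. The new point in Theorems \ref{curve}-\ref{derivatives} is summability over the scales.

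Our last result shows that much more is true generically, at all times at once. Fix $v_0\in L^2_\sigma(\R^3)$. Let $\mathcal S$ be the set of pairs $(v,f)$ such that $f\in\mathcal F$ and $v$ is a suitable weak Leray-Hopf solution on $\R^3\times(0,\infty)$ with data $v_0$ and force $f$. We give $\mathcal S$ the topology of $L^2_{loc}(\R^3\times[0,\infty))\times\mathcal F$, in which it is completely metrizable.

\begin{theorem}\label{generic}
The pairs $(v,f)$ for which $\sigma(t)$ has at most one point for every $t>0$ form a dense $G_\delta$ subset of $\mathcal S$.
\end{theorem}

\subsection{Strategy for the Proof of Theorems \ref{curve}-\ref{derivatives}}
Fix a radial function $0\le\eta\in C_0^\infty(B(0,1))$ with integral one, and set $\eta_r=r^{-3}\eta(\cdot/r)$. Let $X_r(t;x)$ be the trajectory defined by
$$\dot X_r(t;x)=(\eta_r*v)(X_r(t;x),t),\qquad X_r(T;x)=x.$$
Following Vasseur \cite{Vas}, we work in cylinders that move along these trajectories. As in that paper, we use the density $|\nabla v|^2+|\nabla^2\pi|$, whose integral is controlled by the energy.

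With an ordinary $\eps$-regularity criterion, a counting argument bounds $rN(\sigma(T),r)$ by the dissipation in $(T-r^2,T)$. These time intervals are nested, so the same dissipation is used at infinitely many scales. The next proposition removes this difficulty. It shows that a singularity cannot be paid for by dissipation that takes place only at the last moment. Throughout, $\gamma:=\frac1{20}$ and
\begin{equation}\label{Edef}
\mathcal E(x,r):=\frac1r\int_{T-r^2}^T\Big(\frac{T-t}{r^2}\Big)^{\gamma}\int_{B(X_r(t;x),3r)}\big(|\nabla v|^2+|\nabla^2\pi|\big)\,dydt.
\end{equation}

\begin{pro}\label{epsreg}
There is a universal constant $\eps_0\in(0,1)$ with the following property. Let $v$ be a suitable weak Leray-Hopf solution on $\R^3\times(0,T)$ with force $f\in\mathcal F$. Suppose that, for one value of $r\in(0,\sqrt T]$,
\begin{equation}\label{small}
\mathcal E(x,r)\le\eps_0\quad\textrm{and}\quad r^2\|\nabla f\|_{L^1(0,T;L^\infty)}\le\eps_0.
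\end{equation}
Then $(x,T)$ is a regular point. If $f=0$, then in addition
\begin{equation}\label{pointwise}
|\nabla^nv(x,T)|\le C_n\big(r^{-n-1}+r^{-n}M[v(\cdot,T)](x)\big)\quad\textrm{for all }n\ge1,
\end{equation}
where $M$ is the Hardy-Littlewood maximal operator.
\end{pro}

To prove this, we test the local energy inequality with the weight $1/|y|$, as in Section 8 of \cite{CKN}. The obstacle is the harmonic part of the pressure, which \eqref{small} allows to be large near the final time. We therefore cut the weight off on a ball whose radius, after rescaling, shrinks like $|t|^\gamma$. This is fast enough to compensate for the harmonic pressure. It is also slow enough that the energy flux through the boundary of the ball is integrable in time. Shrinking balls were used for a related purpose in Tao's localization of enstrophy \cite{Tao}.

\subsection{Strategy for the Proof of Theorem \ref{generic}}
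The singular set splits into small separated pieces. Near each piece we translate the solution in time, by an amount that depends on the piece. The error is supported in the regular region and is absorbed into the force. We glue by cutting off a vector potential, a standard device which is also used in \cite{CCN} to insert a singularity into a smooth flow.

It remains to make the singular times of different pieces disjoint. By Leray's argument, each such set of times is covered by $o(h^{-1/2})$ intervals of length $h$. Since $\frac12+\frac12=1$, this is just enough for almost every choice of translations to work.

\subsection{Final Remarks}
We do not lower the Hausdorff dimension of $\sigma(T)$ below one for an arbitrary solution. We also do not settle the endpoint regularity problem for the pressure stated in \cite{BW}. Theorem \ref{curve} concerns each time slice and gives no curve through the whole space-time singular set.

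Theorem \ref{generic} is a statement about pairs $(v,f)$, and its proof changes the force. It says nothing about a prescribed force such as $f=0$. Since uniqueness is not assumed, it also does not assert the conclusion for a residual set of forces.

\section{Preliminaries}\label{prelim}
\subsection{General Notation}
We write $B(x,r)$ for the open ball, $B_r:=B(0,r)$, and $Q(z,r):=B(x,r)\times(t-r^2,t)$ for $z=(x,t)$. Repeated indices are summed. The Riesz transforms are $\mathcal R_i$, and $\mathbb P$ is the Leray projector. The letter $C$ stands for a universal constant, which may change from line to line.

A set is \emph{$r$-separated} if its points have mutual distances at least $r$. A maximal $r$-separated subset of $S$ shows that $S$ is covered by $N(S,r)$ balls of radius $r$.

We denote by $\mathcal F$ the Fr\'echet space of divergence-free fields on $\R^3\times(0,\infty)$ that belong to $L^p(0,T;H^k(\R^3))$ for all finite $p$, $k$ and $T$.

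\subsection{Weighted Inequalities}
For $\delta>0$ let $w(y):=(\delta^2+|y|^2)^{-1/2}$. Then $\Delta w\le0$ and $|\nabla w|\le w^2$. The function $w^2$ is comparable to $\min(\delta^{-2},|y|^{-2})$, so it is an $A_1$ weight uniformly in $\delta$. Hence (see Chapter V of \cite{Stein})
\begin{equation}\label{CZ}
\int_{\R^3}|\mathcal R_i\mathcal R_jG|^{\frac32}w^2dy\le C\int_{\R^3}|G|^{\frac32}w^2dy.
\end{equation}
The following inequality comes from \cite{CKN}. We include a proof to display the uniformity in $\delta$.

\begin{lemma}\label{interp}
For $V\in H^1(\R^3)$, put $Y=\int|V|^2w\,dy$ and $Z=\int|\nabla V|^2w\,dy$. Then
$$\int_{\R^3}|V|^3w^2dy\le CY^{\frac12}Z.$$
\end{lemma}
\begin{proof}
We may assume $V\ne0$. Let $R$ range over $\{2^k\delta:k\ge0\}$. For $j=1,2$, the function $w^j$ is comparable to $\sum_RR^{-j}1_{B_R}$. Set
$$a_R=\frac1R\int_{B_R}|V|^2dy,\qquad b_R=\frac1R\int_{B_R}|\nabla V|^2dy,$$
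and let $c_R$ be the mean of $V$ on $B_R$. Then $a_R\le CY$ and $\sum b_R\le CZ$. The H\"older and Poincar\'e-Sobolev inequalities give
$$R^{-2}\int_{B_R}|V-c_R|^3dy\le R^{-2}\|V-c_R\|_{L^2(B_R)}\|V-c_R\|^2_{L^4(B_R)}\le Ca_R^{\frac12}b_R.$$
These terms sum to at most $CY^{1/2}Z$.

It remains to bound $\sum R|c_R|^3$. We have $|c_R|\le CY^{1/2}/R$ and $|c_R-c_{2R}|\le CZ^{1/2}$. Put $R_*=(Y/Z)^{1/2}$. For $R\ge R_*$ we use the first bound. For $R<R_*$, telescoping gives $|c_R|\le CZ^{1/2}(1+\log(R_*/R))$. Therefore
$$\sum_RR|c_R|^3\le CY^{\frac32}R_*^{-2}+CR_*Z^{\frac32}\le CY^{\frac12}Z.\qedhere$$
\end{proof}

We also need the classical form bound for potentials in the Kato class.

\begin{lemma}\label{kato}
Let $0\le V\in L^1(\R^3)$ and $\lambda,\theta>0$. Suppose that
$$\int_{B(x,\lambda)}\frac{V(y)}{|x-y|}dy\le\theta\quad\textrm{whenever }V(x)\ne0.$$
Then, for all $\varphi\in H^1(\R^3)$,
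$$\int_{\R^3} V|\varphi|^2dy\le C\theta\big(\|\nabla\varphi\|_{L^2}^2+\lambda^{-2}\|\varphi\|_{L^2}^2\big).$$
\end{lemma}
\begin{proof}
Let $B$ be a ball of diameter $\lambda$, and let $L=1_B\sqrt V(-\Delta)^{-1/2}$. The kernel of $LL^*$ is $\sqrt{V(x)V(y)}/(4\pi|x-y|)$ on $B\times B$. Schur's test with the function $\sqrt V$ gives $\|LL^*\|\le\theta$. This means that $\int_BV|\varphi|^2dy\le\theta\|\nabla\varphi\|_{L^2}^2$. Apply this to $\zeta_j\varphi$, where $\sum\zeta_j^2=1$ is a partition of unity at scale $\lambda$, and sum over $j$.
\end{proof}

\subsection{Solution Classes and Known Results}
We call $v$ a \emph{suitable weak Leray-Hopf solution} on $\R^3\times(0,T)$ if the following hold.
\begin{itemize}
\item The field $v$ lies in $C_w([0,T];L^2_\sigma(\R^3))\cap L^2(0,T;\dot H^1(\R^3))$. It solves \eqref{NS} in distributions, with $\pi=\mathcal R_i\mathcal R_j(v_iv_j)$.
\item For all $t\in[0,T]$,
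$$\|v(\cdot,t)\|_{L^2}^2+2\int_0^t\|\nabla v\|_{L^2}^2ds\le\|v_0\|_{L^2}^2+2\int_0^t\int_{\R^3}f\cdot v\,dxds.$$
\item In the sense of distributions,
\begin{equation}\label{LEI}
(\partial_t-\Delta)|v|^2+2|\nabla v|^2+\dv\big((|v|^2+2\pi)v\big)\le2f\cdot v.
\end{equation}
\end{itemize}
On $(0,\infty)$ we require this for every finite $T$. A point $z=(x,t)$ with $0<t\le T$ is \emph{regular} if $v\in L^\infty(Q(z,r))$ for some $r>0$. Otherwise it is \emph{singular}.

We use the following known facts, for $f\in\mathcal F$.
\begin{itemize}
\item[(K1)] If $\rho^{-1}\int_{Q(z,\rho)}|\nabla v|^2\to0$ as $\rho\to0$, then $z$ is regular (\cite{CKN}; see \cite{LS} for backward cylinders).
\item[(K2)] For $0<a<b<T$, the singular points with $a\le t\le b$ form a compact set of zero $\mathcal H^1$ measure \cite{CKN}. Near a regular point with $t<T$, the field $v$ and all its space derivatives are bounded \cite{CKN,Ser}.
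\item[(K3)] The set $\mathcal S$ is closed in $L^2_{loc}\times\mathcal F$. If $(v_k,f_k)\to(v,f)$ in $\mathcal S$, and singular points $z_k$ of $v_k$ converge to $z\in\R^3\times(0,\infty)$, then $z$ is singular for $v$. See Section 2 of \cite{RuS}. The argument there uses only compactness and the criterion of \cite{CKN}, which allows for the force.
\item[(K4)] For almost every $t$, $\|\nabla^2\pi(\cdot,t)\|_{L^1(\R^3)}\le C\|\nabla v(\cdot,t)\|_{L^2(\R^3)}^2$. This holds because $-\Delta\pi=\partial_iv_j\partial_jv_i$ lies in the Hardy space \cite{CLMS}.
\end{itemize}

\section{Proof of the weighted $\eps$-regularity criterion (Proposition \ref{epsreg})}
By scaling and translation, we may assume that $r=1$, that $x=0$ and that the time interval is $(-1,0)$. We write $\eps=\eps_0$ and $X(t)=X_1(t;0)$.

\subsection{The moving frame}
The field $\eta*v$ is bounded and continuous, and its space derivatives are bounded. By the equation, its time derivative lies in $L^p_tL^\infty_x$ for all finite $p$. Hence $\dot X$ is bounded and $\ddot X\in L^p$. Set
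\begin{align*}
u(y,t)&=v(X(t)+y,t)-\dot X(t),\\
q(y,t)&=\pi(X(t)+y,t)+\big(\ddot X(t)-f(X(t),t)\big)\cdot y,\\
F(y,t)&=f(X(t)+y,t)-f(X(t),t).
\end{align*}
Then $(u,q)$ solves the Navier-Stokes equations with force $F$. It also satisfies \eqref{LEI}. To see this, take the scalar product of the equation for $v$ with $2\dot X$, subtract it from \eqref{LEI}, and change variables. By the definition of $X$,
\begin{equation}\label{meanzero}
\int\eta(y)u(y,t)\,dy=0\quad\textrm{for all }t.
\end{equation}

Put
$$g(t)=\|\nabla u\|_{L^2(B_3)},\qquad m(t)=g(t)^2+\|\nabla^2q\|_{L^1(B_3)}+\|\nabla F\|_{L^\infty}.$$
By (K4), $m\in L^1(-1,0)$, although we have no universal bound on this norm. The hypothesis \eqref{small} and the Cauchy-Schwarz inequality give
\begin{equation}\label{mbounds}
\int_{-1}^0|t|^\gamma m\,dt\le2\eps,\qquad\int_{-1}^tm\,dt'\le2\eps|t|^{-\gamma},\qquad\int_{-1}^0g\,dt\le C\sqrt\eps.
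\end{equation}

By \eqref{meanzero}, $\|u\|_{L^6(B_3)}\le Cg$. Also $\|F\|_{L^\infty(B_3)}\le Cm$. Test the equation with $\eta$. The time derivative drops out by \eqref{meanzero}, and we get
\begin{equation}\label{meanq}
\Big|\int\eta\nabla q\,dy\Big|\le C(m+g).
\end{equation}
Two applications of the Poincar\'e-Sobolev inequality now give $\|q-c(t)\|_{L^3(B_3)}\le C(m+g)$, where $c(t)$ is the mean of $q$ on $B_3$.

\subsection{A rough bound at the unit scale}
Choose $s\in(-1,-\frac12)$ such that $g(s)^2\le C\eps$ and $s$ is a Lebesgue point of $t\mapsto u(\cdot,t)\in L^2(B_3)$. The local energy inequality can then be integrated from $s$ to almost every $t\in(s,0)$.

Let $\phi\in C_0^\infty(B_3)$ equal one on $B_2$, and let $e(t)=\int\phi^2|u|^2dy$. We obtain
\begin{align*}
e(t)&\le e(s)+C\int_s^t\Big(g^2+\sqrt e\,\big(\|u\|^2_{L^4(B_3)}+\|q-c\|_{L^2(B_3)}+\|F\|_{L^2(B_3)}\big)\Big)dt'\\
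&\le C\eps|t|^{-\gamma}+C\sqrt\eps\,|t|^{-\gamma}\|e\|_{L^\infty(s,t)}^{\frac12}.
\end{align*}
Take the essential supremum over $(s,t)$ and use Young's inequality. Then interpolate between $L^2$ and $L^6$. For almost every $t\in(s,0)$, this gives
\begin{equation}\label{rough}
e(t)\le C\eps|t|^{-2\gamma},\qquad U(t):=\int_{B_2}|u|^3dy\le Ce^{\frac34}g^{\frac32}\le C|t|^{-\frac{3\gamma}2}m^{\frac34}.
\end{equation}

Next we split the pressure. Let $q_1=\mathcal R_i\mathcal R_j(1_{B_2}u_iu_j)$ and $q_2=q-q_1$. Then $\|q_1\|_{L^2}\le Cg^2$, and $q_2$ is harmonic in $B_2$. The mean value property gives $q_2=\eta*q-\eta*q_1$ on $B_1$. Hence $\|\nabla^2q_2\|_{L^\infty(B_1)}\le Cm$, and \eqref{meanq} gives $|\nabla q_2(0,t)|\le C(m+g)$. Thus
\begin{equation}\label{hbound}
h:=F-\nabla q_2\quad\textrm{satisfies}\quad\|h\|_{L^\infty(B_1)}\le C(m+g).
\end{equation}
In $B_1$, the local energy inequality holds with pressure $q_1$ and force $h$.

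\subsection{The weighted energy on a shrinking ball}
Choose $\ell_0\in(0,1]$ so small that $\ell_0\int_{-1}^0m\,dt\le\eps$, and set
$$\ell(t)=\tfrac14\big(|t|^\gamma+\ell_0\big).$$
No constant below depends on $\ell_0$.

Let $\chi_0\in C_0^\infty(B_1)$ be radial, radially nonincreasing and equal to one on $B_{1/2}$. Fix $y_0\in B_{1/2}$ and $\delta>0$. Define
$$\chi=\chi_0\Big(\frac{y-y_0}{\ell(t)}\Big),\qquad w=(\delta^2+|y-y_0|^2)^{-\frac12},\qquad\psi=\chi^2w,$$
$$Y(t)=\int\psi|u|^2dy,\qquad Z(t)=\int\psi|\nabla u|^2dy.$$
The function $\psi$ is supported in $B_1$ and satisfies
$$\partial_t\psi\le0,\qquad\Delta\psi\le C\ell^{-3},\qquad|\nabla\psi|\le w^2+C\ell^{-2},\qquad\int\psi\,dy\le C\ell^2.$$
We estimate the terms of the local energy inequality with test function $\psi$.

The linear term satisfies
$$\int|u|^2(\partial_t+\Delta)\psi\,dy\le C\ell^{-3}e.$$
By \eqref{hbound} and the Cauchy-Schwarz inequality, the force term satisfies
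$$2\int\psi\,h\cdot u\,dy\le C\ell\,(m+g)\sqrt Y.$$
For the flux we use \eqref{CZ}, its unweighted version, and the bound $w\le2/\ell$ outside $\{\chi=1\}$. We then apply Lemma \ref{interp} to $V=\chi u$. This gives
\begin{align*}
\int\big(|u|^2+2|q_1|\big)|u||\nabla\psi|\,dy&\le C\int_{B_2}|u|^3(w^2+\ell^{-2})\,dy\\
&\le C\int|\chi u|^3w^2dy+C\ell^{-2}U\\
&\le C\sqrt Y\,(Z+\ell^{-3}e)+C\ell^{-2}U.
\end{align*}
Altogether, there is a universal $C_1\ge1$ such that, for almost every $t\in(s,0)$,
\begin{equation}\label{weighted}
Y(t)+2\int_s^tZ\,dt'\le Y(s)+\int_s^t\Big(C_1\sqrt Y\,Z+(1+\sqrt Y)\,a\Big)dt',
\end{equation}
where
$$a=C\big(\ell^{-3}e+\ell^{-2}U+\ell(m+g)\big).$$

Each part of $a$ has a small integral. By \eqref{mbounds} and the choice of $\ell_0$, we have $\int_s^0\ell(m+g)\,dt\le C\sqrt\eps$. By \eqref{rough} and H\"older's inequality,
$$\int_s^0\ell^{-3}e\,dt\le C\eps\int_{-1}^0|t|^{-5\gamma}dt,$$
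$$\int_s^0\ell^{-2}U\,dt\le C\int_{-1}^0(|t|^\gamma m)^{\frac34}|t|^{-\frac{17\gamma}4}dt\le C\eps^{\frac34}\Big(\int_{-1}^0|t|^{-17\gamma}dt\Big)^{\frac14}.$$
Both integrals on the right converge, because $17\gamma<1$. Hence $\int_s^0a\,dt\le C\sqrt\eps$. Moreover, $Y(s)\le C\|u(\cdot,s)\|_{L^6(B_1)}^2\le C\eps$.

We close \eqref{weighted} by a continuity argument. For fixed $\delta$, the function $Y$ is bounded and $Z$ is integrable. So
$$\Phi(t):=Y(s)+\int_s^t\Big((C_1\sqrt Y-1)Z+(1+\sqrt Y)\,a\Big)dt'$$
is continuous, and $Y(t)+\int_s^tZ\,dt'\le\Phi(t)$ almost everywhere. Suppose that $\Phi\le C_1^{-2}$ on $[s,t]$. Then $C_1\sqrt Y\le1$ almost everywhere on that interval, and therefore
$$\Phi(t)\le Y(s)+2\int_s^0a\,dt'\le C\sqrt\eps.$$
For small $\eps$, the right-hand side is less than $C_1^{-2}$. It follows that $\Phi\le C\sqrt\eps$ on all of $[s,0)$.

Now let $\delta\to0$ along a sequence. For every $y_0\in B_{1/2}$, we obtain
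\begin{equation}\label{final}
\operatorname*{ess\,sup}_{s<t<0}\int_{B(y_0,\ell(t)/2)}\frac{|u|^2}{|y-y_0|}dy+\int_s^0\int_{B(y_0,\ell_0/8)}\frac{|\nabla u|^2}{|y-y_0|}dydt\le C\sqrt\eps.
\end{equation}

\subsection{Regularity}
Let $y_0\in B_{1/2}$ and $t_0\in(s,0]$, and put $z=(X(t_0)+y_0,t_0)$. Recall that $\dot X$ is bounded. So, for small $\rho$, the cylinder $Q(z,\rho)$ lies in the region $|y-y_0|<2\rho$ of the moving frame. Hence
$$\frac1\rho\int_{Q(z,\rho)}|\nabla v|^2dxdt\le2\int_s^0\int_{B(y_0,2\rho)}\frac{|\nabla u|^2}{|y-y_0|}dydt.$$
By \eqref{final}, the right-hand side tends to zero with $\rho$. By (K1), $z$ is regular. The choice $(y_0,t_0)=(0,0)$ proves the first assertion of Proposition \ref{epsreg}.

\subsection{Bounds on the derivatives}
Assume now that $f=0$. We have just shown that $B_{1/2}\times(s,0)$ consists of regular points. On this set, $\omega=\curl u$ is smooth in space and locally Lipschitz in time, and it solves
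\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=\curl(u\times\omega).
\end{equation}

Apply \eqref{final} to a countable dense set of centres $y_0$, and use Fatou's lemma. For almost every $t$, the bound on the first term then holds for all $y_0\in B_{1/2}$. Lemma \ref{kato}, with $V=1_{B_{1/2}}|u|^2$, gives
\begin{equation}\label{form}
\int_{B_{1/2}}|u|^2|\varphi|^2dy\le C\sqrt\eps\,\big(\|\nabla\varphi\|_{L^2}^2+|t|^{-2\gamma}\|\varphi\|_{L^2}^2\big).
\end{equation}
Let $\zeta\in C_0^\infty(B_{1/2})$ equal one on $B_{1/3}$. Testing \eqref{vort} with $\zeta^2\omega$ yields
$$\frac{d}{dt}\|\zeta\omega\|_{L^2}^2+\|\nabla(\zeta\omega)\|_{L^2}^2\le C\int|u|^2|\zeta\omega|^2dy+Cg^2.$$
For small $\eps$, \eqref{form} reduces this to
$$\frac d{dt}\|\zeta\omega\|_{L^2}^2\le C|t|^{-2\gamma}\|\zeta\omega\|_{L^2}^2+Cg^2.$$
Start from a time in $(-\frac12,-\frac14)$ at which $g^2\le C$. Gronwall's lemma and \eqref{mbounds} give $\|\omega\|^2_{L^2(B_{1/3})}\le C|t|^{-\gamma}$ on $(-\frac14,0)$. By \eqref{rough} and the interior div-curl estimate, $\|u\|_{L^6(B_{1/4})}\le C|t|^{-\gamma}$. Since $16\gamma<1$, on $B_{1/4}\times(-\frac14,0)$ we have the universal bounds
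$$\|u\|_{L^{16}_tL^6_y}+\|\omega\|_{L^2_{t,y}}\le C.$$

As $\frac2{16}+\frac36<1$, Serrin's iteration \cite{Ser} for the linear equation \eqref{vort} bounds $\omega$ by a universal constant in a smaller cylinder. Higher derivatives follow by induction, with the cylinder shrinking at each step. Suppose that $\omega$ is bounded in $L^\infty_tC^n_y$.
\begin{itemize}
\item The div-curl estimate bounds $u$ in $L^{16}_tC_y^{n,1/2}$. Hence $u\times\omega$ is bounded in $L^{16}_tC^n_y$.
\item For a source in divergence form that is $L^{16}$ in time, interior heat estimates gain any order of space regularity below $1-\frac2{16}$. So $\omega$ is bounded in $L^\infty_tC_y^{n,1/2}$.
\item Now $u\times\omega$ is bounded in $L^{16}_tC_y^{n,1/2}$. The same heat estimates bound $\omega$ in $L^\infty_tC_y^{n+1}$.
\end{itemize}
By weak continuity in time, these bounds hold at $t=0$ as well. Thus, for each $n$, the field $\curl v(\cdot,0)$ is bounded in $C^n(B_{c_n})$, with $c_n>0$ and the bound depending only on $n$. Interior estimates for $-\Delta v=\curl\curl v$ give
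$$|\nabla^nv(0,0)|\le C_n\Big(1+\int_{B_{c_n}}|v(y,0)|\,dy\Big).$$
Undoing the scaling proves \eqref{pointwise}. \qed

\section{Proof of the estimates on a time slice (Theorems \ref{curve}-\ref{derivatives})}
For $0<r\le\sqrt T$, define the open set
$$E_r:=\{x\in\R^3:\mathcal E(x,r)>\eps_0\}.$$
Moving cylinders that end at separated points may overlap at earlier times. To avoid this, we follow each cylinder backwards only until it has collected the amount $\eps_0$.

\begin{lemma}\label{count}
For $0<r\le\sqrt T$,
\begin{equation}\label{counting}
N(E_r,r)\le\frac Cr\int_{T-r^2}^T\Big(\frac{T-t}{r^2}\Big)^\gamma\|\nabla v(\cdot,t)\|_{L^2(\R^3)}^2dt.
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $r=1$ and the time interval is $(-1,0)$. Let $x_1,\dots,x_N\in E_1$ be $1$-separated. Put $X_i=X_1(\cdot\,;x_i)$ and
$$m_i(t)=\int_{B(X_i(t),3)}\big(|\nabla v|^2+|\nabla^2\pi|\big)dy.$$
For each $i$ there is $t_i\in(-1,0)$ with $\int_{t_i}^0|t|^\gamma m_i\,dt=\eps_0$. By the Cauchy-Schwarz inequality,
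$$\int_{t_i}^0\|\nabla(\eta*v)\|_{L^\infty(B(X_i(t),1))}dt\le C\int_{t_i}^0\sqrt{m_i}\,dt\le C_2,$$
with $C_2$ universal.

Let $j\ne i$ and $d=|X_i-X_j|$. Then $d(0)\ge1$. Whenever $d\le1$, we have
$$|\dot d|\le d\,\|\nabla(\eta*v)\|_{L^\infty(B(X_i,1))}.$$
Hence $d\ge e^{-C_2}$ on $[t_i,0]$. So, at each time $t$, the points $X_i(t)$ with $t_i\le t$ are $e^{-C_2}$-separated. The corresponding balls $B(X_i(t),3)$ therefore have universally bounded overlap. Using (K4), we conclude that
$$N\eps_0=\int_{-1}^0|t|^\gamma\sum_{i:\,t_i\le t}m_i(t)\,dt\le C\int_{-1}^0|t|^\gamma\|\nabla v\|_{L^2(\R^3)}^2dt.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{curve}}
By Proposition \ref{epsreg}, $\sigma(T)\subset E_r$ for every $r\le R$. Lemma \ref{count} and Fubini's theorem give
\begin{align*}
\int_0^RN(\sigma(T),r)\,dr&\le C\int_{T-R^2}^T\|\nabla v\|_{L^2}^2\,(T-t)^\gamma\int_{\sqrt{T-t}}^\infty\frac{dr}{r^{1+2\gamma}}\,dt\\
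&=\frac C{2\gamma}\,D.
\end{align*}
This proves \eqref{entropy}. The convergence of the inner integral is where the weight is needed.

We now build the curves. Let $r_k=2^{-k}R$ and $N_k=N(\sigma(T),r_k)$. Since $N$ is nonincreasing in $r$, \eqref{entropy} gives $\sum_{k\ge0}r_kN_k\le CD$. Choose finite sets $P_0\subset P_1\subset\cdots$, where $P_k$ is a maximal $r_k$-separated subset of $\sigma(T)$. Each point of $\sigma(T)$ is within distance $r_k$ of $P_k$.

Start with one constant closed curve at each point of $P_0$. There are at most $N_0\le CD/R$ of these. Suppose that the curves of stage $k$ pass through all points of $P_k$. For each point of $P_{k+1}\setminus P_k$, insert a straight excursion from a nearest point of $P_k$ to that point and back. This adds at most $2r_kN_{k+1}$ to the total length.

At every stage, the total length is therefore at most $4\sum r_kN_k\le CD$. Parametrize the curves on $[0,1]$ with constant speed. By the Arzel\`a-Ascoli theorem, along a subsequence they converge uniformly to Lipschitz curves. The total length of the limits is at most $CD$, by lower semicontinuity.

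The union of the limit curves is compact and contains every $P_k$. Hence it contains $\sigma(T)$. Joining these finitely many curves by segments gives a single curve of finite length. \qed

\subsection{Proof of Theorem \ref{derivatives}}
Let $r_k=2^{-k}\sqrt T$. The set $E_r$ is covered by $N(E_r,r)$ balls of radius $r$. So Lemma \ref{count} gives
\begin{equation}\label{volumes}
\sum_{k\ge0}\frac{|E_{r_k}|}{r_k^2}\le C\int_0^T\|\nabla v\|_{L^2}^2\sum_{k:\,r_k^2\ge T-t}\Big(\frac{T-t}{r_k^2}\Big)^\gamma dt\le C\|v_0\|_{L^2}^2.
\end{equation}
In particular, for almost every $x$ there is a least $k=k(x)$ such that $x\notin E_{r_k}$. By \eqref{pointwise} and Young's inequality,
$$|\nabla^nv(x,T)|^{\frac2{n+1}}\le C_n\Big(r_{k(x)}^{-2}+M[v(\cdot,T)](x)^2\Big).$$
If $k(x)\ge1$, then $x\in E_{r_{k(x)-1}}$. Hence
$$r_{k(x)}^{-2}\le\frac1T+4\sum_{k\ge0}r_k^{-2}1_{E_{r_k}}(x).$$
The estimate \eqref{trace} now follows from \eqref{volumes}, the boundedness of $M$ on $L^2$, and the energy inequality. \qed

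\section{Proof of the generic reduction to one point (Theorem \ref{generic})}
\begin{lemma}\label{difference}
Let $(v,f)\in\mathcal S$ and $0<a<b<\infty$. Put $\Sigma=\{t\in[a,b]:\sigma(t)\ne\emptyset\}$. Then $\Sigma$ and the difference set $\Sigma-\Sigma$ have Lebesgue measure zero.
\end{lemma}
\begin{proof}
Apply Proposition \ref{epsreg} and Lemma \ref{count} with $r=\sqrt h$. For all small $h$ and all $t\in\Sigma$, we get
$$\int_{t-h}^t\|\nabla v\|_{L^2}^2ds\ge\frac{\sqrt h}{C}.$$
Let $\Sigma_h$ be the $h$-neighbourhood of $\Sigma$. Summing over an $h$-separated subset of $\Sigma$ gives
$$N(\Sigma,h)\le Ch^{-\frac12}\int_{\Sigma_h}\|\nabla v\|_{L^2}^2ds.$$
Thus $|\Sigma_h|=O(\sqrt h)$, and $\Sigma$ is null. The last integral then tends to zero with $h$, so $N(\Sigma,h)=o(h^{-1/2})$. Finally, $\Sigma-\Sigma$ is covered by $N(\Sigma,h)^2=o(1/h)$ intervals of length $4h$.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
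For an integer $k\ge2$, let $\mathcal O_k$ be the set of pairs in $\mathcal S$ that have no two singular points $(x,t)$ and $(y,t)$ with
$$|x|,|y|\le k,\qquad\tfrac1k\le t\le k,\qquad|x-y|\ge\tfrac1k.$$
The set in Theorem \ref{generic} is $\bigcap_k\mathcal O_k$. By (K3), $\mathcal S$ is completely metrizable and each $\mathcal O_k$ is open. By Baire's theorem, it is enough to prove that each $\mathcal O_k$ is dense. Fix $k$ and $(v,f)\in\mathcal S$.

\medskip
\noindent{\bf Step 1: separating the singular set.}
By Lemma \ref{difference}, there are times $a\in(0,\frac1k)$ and $b>k$ at which $v$ has no singular points. Let $S$ be the singular set in $\R^3\times[a,b]$, and let $\Sigma$ be its projection to the time axis.

By (K2), $S$ is compact and $\mathcal H^1$-null, so it is totally disconnected. It is therefore a finite union of disjoint compact sets $S_1,\dots,S_J$, each of diameter less than $\frac1k$. Choose cut-off functions $\chi_i\in C_0^\infty(\R^3\times(a,b))$ with disjoint supports, such that $0\le\chi_i\le1$ and $\chi_i=1$ near $S_i$.

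Let $\Gamma$ be the closure of $\bigcup_i\{0<\chi_i<1\}$. It is a compact set of regular points. Outside $\Gamma$, each $\chi_i$ is locally equal to $0$ or to $1$.

\medskip
\noindent{\bf Step 2: regularity near $\Gamma$.}
Let $A=(-\Delta)^{-1}\curl v$, so that $v=\curl A$. On bounded time intervals, $A\in L^\infty_t(\dot H^1\cap L^6)$. Since $v\otimes v\in L^\infty_tL^1\subset L^\infty_tH^{-2}$, we also have $\pi\in L^\infty_tH^{-2}$. For the same reason, for every finite $p$,
$$\partial_tA=-\curl v+(-\Delta)^{-1}\curl\big(f-\dv(v\otimes v)\big)\in L^p_t(H^{-2}+L^6).$$

Near $\Gamma$, all space derivatives of $v$ are bounded. Interior elliptic estimates give the same for $\pi$ and $A$. The equation then puts $\partial_tv$ in $L^p_tC^n_x$ near $\Gamma$, for all finite $p$ and $n$. Since $-\Delta\partial_tA=\curl\partial_tv$, the same is true of $\partial_tA$.

\medskip
\noindent{\bf Step 3: local translations in time.}
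Write $G^\tau(x,t)=G(x,t+\tau)$. For small $\tau=(\tau_1,\dots,\tau_J)\in\R^J$, define
$$\tilde v=v+\sum_i\curl\big(\chi_i(A^{\tau_i}-A)\big),\qquad\tilde\pi=\pi+\sum_i\chi_i(\pi^{\tau_i}-\pi).$$
The field $\tilde v$ is divergence-free, weakly continuous in time and in the energy class. It equals $v$ for $t\le a$. Outside $\Gamma$, the pair $(\tilde v,\tilde\pi)$ locally equals either $(v,\pi)$ or one of the translates $(v^{\tau_i},\pi^{\tau_i})$. Consequently
$$\partial_t\tilde v-\Delta\tilde v+\tilde v\cdot\nabla\tilde v+\nabla\tilde\pi=f+\sum_i\chi_i(f^{\tau_i}-f)+H_\tau=:G_\tau,$$
where $H_\tau$ is supported in $\Gamma$.

By Step 2 and the continuity of translations in $L^p$, we have $H_\tau\to0$ in every $L^p_tH^n_x$ with $p<\infty$, as $\tau\to0$. Set $\tilde f=\mathbb PG_\tau$, and absorb the gradient part of $G_\tau$ into the pressure. Then $\tilde f\to f$ in $\mathcal F$ and $\tilde v\to v$ in $L^2_{loc}$.

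We check that $(\tilde v,\tilde f)\in\mathcal S$. Inequality \eqref{LEI} is a local property. Outside $\Gamma$ it is inherited from $v$ and its translates. Near $\Gamma$ it holds with equality, by Step 2. Testing it with cut-off functions that increase to one gives the global energy inequality between almost every pair of times. Since $\tilde v=v$ on $[0,a]$, the energy inequality from time zero follows for almost every $t$. It extends to every $t$ by weak lower semicontinuity.

\medskip
\noindent{\bf Step 4: choice of the translations.}
For small $\tau$, the singular points of $\tilde v$ in $\R^3\times[a,b]$ lie in the union of the sets $S_i-(0,\tau_i)$. Suppose that two of them have the same time coordinate and come from different pieces $S_i$ and $S_j$. Then $\tau_i-\tau_j\in\Sigma-\Sigma$. By Lemma \ref{difference}, this can happen only for a null set of $\tau\in\R^J$.

For every other small $\tau$, simultaneous singular points belong to the same piece. Their distance is then less than $\frac1k$, so $(\tilde v,\tilde f)\in\mathcal O_k$. Letting $\tau\to0$ through such values shows that $\mathcal O_k$ is dense. \qed

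\begin{thebibliography}{99}

\bibitem{BW} T. Barker and W. Wang, \emph{Estimates of the singular set for the Navier-Stokes equations with supercritical assumptions on the pressure}, arXiv:2111.15444.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier-Stokes equations}, Comm. Pure Appl. Math. 35 (1982).

\bibitem{CCN} S. Cao, Z. Chi and P. Nie, \emph{Density of forces producing Navier-Stokes blowup}, arXiv:2609.10262.

\bibitem{CL} H. J. Choe and J. L. Lewis, \emph{On the singular set in the Navier-Stokes equations}, J. Funct. Anal. 175 (2000).

\bibitem{CV} K. Choi and A. Vasseur, \emph{Estimates on fractional higher derivatives of weak solutions for the Navier-Stokes equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993).

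\bibitem{Con} P. Constantin, \emph{Navier-Stokes equations and area of interfaces}, Comm. Math. Phys. 129 (1990).

\bibitem{LS} O. A. Ladyzhenskaya and G. A. Seregin, \emph{On partial regularity of suitable weak solutions to the three-dimensional Navier-Stokes equations}, J. Math. Fluid Mech. 1 (1999).

\bibitem{LR} Z. Lei and X. Ren, \emph{Quantitative partial regularity of the Navier-Stokes equations and applications}, Adv. Math. 445 (2024).

\bibitem{LR2} Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{Le} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934).

\bibitem{LCR} Y. Lu, R. Chi and W. Ren, \emph{An $\eps$-regularity criterion at one scale for 3-D Navier-Stokes equations and improved upper bound on the box dimension of the interior singular set}, arXiv:2610.17569.

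\bibitem{RS} J. C. Robinson and W. Sadowski, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for suitable weak solutions of the three-dimensional Navier-Stokes equations}, Nonlinearity 22 (2009).

\bibitem{RuS} W. Rusin and V. \v{S}ver\'ak, \emph{Minimal initial data for potential Navier-Stokes singularities}, J. Funct. Anal. 260 (2011).

\bibitem{Sch} V. Scheffer, \emph{Partial regularity of solutions to the Navier-Stokes equations}, Pacific J. Math. 66 (1976).

\bibitem{Ser} J. Serrin, \emph{On the interior regularity of weak solutions of the Navier-Stokes equations}, Arch. Rational Mech. Anal. 9 (1962).

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{Tao} T. Tao, \emph{Localisation and compactness properties of the Navier-Stokes global regularity problem}, Anal. PDE 6 (2013).

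\bibitem{Vas} A. Vasseur, \emph{Higher derivatives estimate for the 3D Navier-Stokes equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

\bibitem{VY} A. Vasseur and J. Yang, \emph{Second derivatives estimate of suitable solutions to the 3D Navier-Stokes equations}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{WY} Y. Wang and M. Yang, \emph{Improved bounds for box dimensions of potential singular points to the Navier-Stokes equations}, Nonlinearity 32 (2019).

\bibitem{Yang} J. Yang, \emph{Vorticity interior trace estimates and higher derivative estimates via blow-up method}, arXiv preprint (2023).

\end{thebibliography}

\end{document}
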